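# The endpoint maximal estimate for dispersive equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $a>0$ with $a\ne1$ we prove
$$\Big\|\sup_{|t|\le1}|e^{it|D|^a}f|\Big\|_{L^2(\mathbb R)}\lesssim\|f\|_{H^{a/4}(\mathbb R)}.$$
The result holds for general symbols of order $a$. It gives the endpoint $H^{1/2}$ for the Schrödinger equation and the endpoint $H^{3/4}$ for the Airy equation. For $0<a<1$ it settles the endpoint of Carleson's convergence problem on the line.

## 1. Introduction

Let
$$S_tf(x)=\frac1{2\pi}\int_{\mathbb R}e^{i(x\xi+t\phi(\xi))}\widehat f(\xi)\,d\xi,$$
and consider the estimate
$$\Big\|\sup_{|t|\le1}|S_tf|\Big\|_{L^2(\mathbb R)}\le C\|f\|_{H^s(\mathbb R)}.\tag{1}$$

### Previous results

Let $\phi(\xi)=|\xi|^a$.

* For $a>1$, (1) holds if $s>a/4$ and fails if $s<a/4$; see Sjölin [Sj]. Kenig, Ponce and Vega [KPV] proved the Airy version for $s>3/4$ in their work on the KdV equation.
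* For $a=2$, Rogers and Villarroya [RV] found the sharp conditions for the $H^s\to L^q(\mathbb R)$ estimate for every $q\neq2$.
* For $0<a<1$, Walther [Wa] showed that $S_tf\to f$ almost everywhere for $f\in H^s$ if $s>a/4$, and that this can fail if $s<a/4$.
* At $s=a/4$, the best result I know is due to Dimou and Seeger [DS]. They prove (1) with the smaller Besov space $B^{a/4}_{2,1}$ in place of $H^{a/4}$.

Dimou and Seeger [DS, §1, Remark (iv)] list two open problems: almost everywhere convergence in $H^{a/4}$ for $0<a<1$, and the global estimate at $s=a/4$ for $a>1$. We solve both. The recent preprints [OA] announce endpoint convergence for $a=2$ in dimensions $n\ge2$. That is a different problem, and we do not use those results.

### New results

Fix $a>0$ with $a\neq1$. Let $\phi:\mathbb R\to\mathbb R$ be measurable and locally bounded. Assume that for large $|\xi|$ it is $C^3$ and
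$$|\phi'(\xi)|\sim|\xi|^{a-1},\qquad|\phi''(\xi)|\sim|\xi|^{a-2},\qquad|\phi'''(\xi)|\lesssim|\xi|^{a-3}.\tag{2}$$
Examples are $|\xi|^a$, $\xi^3$, $\xi|\xi|$ and $\sqrt{\xi\tanh\xi}$. Let $\Pi_0$ be the Fourier projection to $|\xi|<2$. For $k\ge1$ let $\Pi_k$ be the projection to $2^k\le|\xi|<2^{k+1}$.

**Theorem 1.** *For all $f\in H^{a/4}(\mathbb R)$,*
$$\Big\|\sup_{|t|\le1}\sum_{k\ge0}|S_t\Pi_kf|\Big\|_{L^2(\mathbb R)}\le C_\phi\|f\|_{H^{a/4}(\mathbb R)}.$$
*In particular, (1) holds with $s=a/4$. For almost every $x$, the series $S_tf(x)=\sum_kS_t\Pi_kf(x)$ converges uniformly in $|t|\le1$, and $S_tf(x)\to f(x)$ as $t\to0$.*

Together with Walther's result, this shows that for $0<a<1$, the convergence $e^{it|D|^a}f\to f$ a.e. holds for all $f\in H^s(\mathbb R)$ **if and only if** $s\ge a/4$. Section 6 shows that the maximal estimate is also optimal in the scale $B^s_{2,q}$.

The main step is an inverse theorem for a single frequency block. Call $(\Omega,\Phi,\psi)$ *$A$-admissible* if $\Omega$ is a compact interval with $|\Omega|\ge1$, $\Phi\in C^3(\Omega)$ is real, $\psi\in C^3(\mathbb R)$ is supported in $\Omega$, and
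$$A^{-1}\le|\Phi''|\le A,\qquad|\Phi'''|\le A|\Omega|^{-1},\qquad|\psi^{(j)}|\le A|\Omega|^{-j}\quad(0\le j\le3).$$
For measurable $\gamma:[0,1]\to\mathbb R$ and $F\subset[0,1]$, put
$$Ug(x)=\int e^{i(\gamma(x)\eta-x\Phi(\eta))}\psi(\eta)g(\eta)\,d\eta,$$
$$D(F)=\sup_{\eta\in\Omega,\ b\in\mathbb R}\big|\{x\in F:|\gamma(x)-\Phi'(\eta)x-b|\le1\}\big|.$$

**Theorem 2.** *There is an absolute constant $\theta\in(0,1/2)$ such that, for all $A$-admissible triples and all $\gamma$ and $F$,*
$$\int_F|Ug|^2\le C_A\big(D(F)^\theta+|\Omega|^{-1}\big)\|g\|_2^2.$$

Thus, for large $|\Omega|$, the usual $TT^*$ bound is nearly attained only when a substantial part of the graph of $\gamma$ follows one line. It is essential that there is no loss of $|\Omega|^\varepsilon$.

### Method and credit

One step uses an idea of Shiraki [Sh]. He avoids the time localization lemma by decomposing the set of pairs on which the $TT^*$ kernel lives. Pairs forming a small set are estimated trivially, oscillation is used on the others, and the directions are covered by a controlled number of intervals.

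We likewise estimate the pairs near the diagonal trivially. For the others, we extract a small set of pairs and intervals of directions from the linearizing function $\gamma$. The extraction uses the incidence theorem of Wang and Wu, and each interval of directions is then handled by decoupling. These two tools were combined in [WW1] and in Wu's weighted estimates [Wu], which carry $\varepsilon$-losses. We also use Wolff's two-ends reduction [Wo]. Sorting wave packets by their density relative to a linearizing function goes back to Fefferman [Fe].

Operator norms are $L^2$ norms unless otherwise indicated, and we identify kernels with their operators.

## 2. Two quoted theorems

The first is $\ell^2$ decoupling for plane curves of nonzero curvature, written after an affine rescaling.

**Theorem A** (Bourgain–Demeter [BD, Theorem 1.1 and §7]). *Let $\omega$ be an interval of length $M\ge1$. Let $\Phi\in C^3(\omega)$ satisfy $A^{-1}\le|\Phi''|\le A$ and $|\Phi'''|\le A/M$. Suppose that for each $n\in\mathbb Z$, $H_n$ has Fourier support in*
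$$\{(\mu,\eta):\eta\in\omega\cap[n-1,n+1],\ |\mu+\Phi(\eta)|\le1\}.$$
*Then for every $\nu>0$,*
$$\Big\|\sum_nH_n\Big\|_{L^6(\mathbb R^2)}\le C_{A,\nu}M^\nu\Big(\sum_n\|H_n\|_{L^6(\mathbb R^2)}^2\Big)^{1/2}.$$

**Theorem B** (Wang–Wu [WW1, Theorem 2.1]; see also [WW2, Theorems 1.3 and 1.5]). *Let $0<\varepsilon_2<\varepsilon_1<1$ and $0<\delta<1$. Let $\mathcal L$ be a set of lines in the plane with $\delta$-separated directions. For $\ell\in\mathcal L$ let $Y(\ell)$ be a union of $\delta$-discs contained in the unit disc and in the $\delta$-neighbourhood of $\ell$. Suppose that $|Y(\ell)|\ge\lambda\delta$, and that*
$$|Y(\ell)\cap J|\le\delta^{\varepsilon_2}|Y(\ell)|$$
*for every $\delta\times\delta^{\varepsilon_1}$ tube $J$ in that neighbourhood. Then for every $\nu>0$,*
$$\Big|\bigcup_\ell Y(\ell)\Big|\ge c_{\nu,\varepsilon_1,\varepsilon_2}\,\delta^{\nu+\varepsilon_1/2}\lambda^{1/2}\sum_\ell|Y(\ell)|.$$

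## 3. Lines near a graph

Let $(v_n)$ be a countable family of real numbers such that
$$\#\{n:v_n\in I\}\lesssim|I|\quad\text{for every interval $I$ with }|I|\ge1.\tag{3}$$
Let $\mathbb P$ be the set of pairs $p=(n,b)$ with $b\in\mathbb Z$. Write $v_p=v_n$ for the *slope* of $p$, and $b_p=b$. For a measurable $\gamma:[0,1]\to\mathbb R$ put
$$\Delta_p(x)=|\gamma(x)-v_px-b_p|.$$
Constants in this section may depend on the constant in (3), but never on $\gamma$.

**Lemma 3.** *Let $w\ge1$ and $0<\alpha\le1$.*

1. *For $x\ne x'$ in $[0,1]$, the number of $p$ with $\Delta_p(x),\Delta_p(x')\le w$ is $O(w^2/|x-x'|)$.*
2. *The number of $p$ with $|\{x:\Delta_p(x)\le w\}|\ge\alpha$ is $O(w^2\alpha^{-2}\log(4/\alpha))$.*

*Proof.* In part 1, $v_p$ lies in an interval of length $4w/|x-x'|$, and each $n$ allows $O(w)$ values of $b$.

For part 2, note that if $|E|\ge\alpha$, then the pairs in $E\times E$ with $|x-x'|\ge\alpha/4$ have measure at least $\alpha^2/2$. Now integrate part 1 over $\{|x-x'|\ge\alpha/4\}$. ∎

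The next lemma concerns about $Q^2$ lines, each close to about $1/Q$ of the graph. If they join many pairs of points, then many of their slopes lie in one interval of length about $Q$.

**Lemma 4.** *There is an absolute $\varepsilon\in(0,1/100)$ such that the following holds for all sufficiently large $Q$. Let $F\subset[0,1]$ be measurable, and put*
$$w=Q^\varepsilon,\qquad F_p=\{x\in F:\Delta_p(x)\le w\},\qquad G(P)=\bigcup_{p\in P}F_p\times F_p.$$
*Suppose that $P\subset\mathbb P$ satisfies*
$$\#P\le Q^{2+\varepsilon},\qquad|F_p|\le Q^{-1+4\varepsilon}\quad(p\in P),\tag{4}$$
*and that $|G(P)|\ge Q^{-\varepsilon}$. Then there is $P_*\subset P$ with $\#P_*\ge Q^{2-1/20}$ whose slopes lie in an interval of length $Q^{21/20}$.*

*Proof.* Let $\sigma>0$ be a small absolute constant, fixed at the end, and put $\varepsilon=\sigma^2/10$. We write $u\gtrapprox u'$ if $u\ge Q^{-C\sigma}u'$ for all large $Q$, where $C$ is absolute and independent of $\sigma$. This notation absorbs constants, and fixed powers of $w$ and $\log Q$.

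*Step 1: a polynomial bound on the spread of slopes.* Put
$$P(x)=\{p\in P:x\in F_p\},\qquad G_x=\bigcup_{p\in P(x)}F_p.$$
Since $\int|G_x|\,dx=|G(P)|$, we have $|G_x|\ge Q^{-\varepsilon}/2$ on a set of measure at least $Q^{-\varepsilon}/2$.

We also have $|F_p\cap F_{p'}|\le4w/|v_p-v_{p'}|$. So the union of these intersections over pairs with $|v_p-v_{p'}|>Q^6$ has measure at most $4Q^{-2+3\varepsilon}$. Removing it leaves a set $X_1$ with $|X_1|\gtrapprox1$. For $x\in X_1$, we have $|G_x|\ge Q^{-\varepsilon}/2$ and the slopes of $P(x)$ lie in an interval of length $Q^6$.

The choices made for each $x$ below can be taken to depend only on the set $P(x)$. This set takes finitely many values, so the choices are measurable.

*Step 2: two-ends reduction.* Fix $x\in X_1$. Partition $G_x$ into measurable pieces $G_{x,p}\subset F_p$, $p\in P(x)$. The pieces of measure less than $Q^{-3}$ have total measure at most $Q^{-1+\varepsilon}$. By dyadic pigeonholing, there is $P_1(x)\subset P(x)$ whose pieces have equal measure up to a factor $2$, and total measure $\gtrapprox1$.

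Among closed intervals $I$ whose length is a power of two in $[1,2Q^6]$, choose one maximizing
$$|I|^{-\sigma}\,\#\{p\in P_1(x):v_p\in I\}.$$
Let $M(x)$ be its length, and let $P_2(x)$ be the set of $p\in P_1(x)$ with slope in it. By Step 1, $\#P_2(x)\ge(2Q^6)^{-\sigma}\#P_1(x)$. Using also (4), we get
$$\Big|\bigcup_{p\in P_2(x)}F_p\Big|\gtrapprox1,\qquad\#P_2(x)\gtrapprox Q.\tag{5}$$
By maximality, every interval $I$ with $|I|\ge1$ satisfies
$$\#\{p\in P_2(x):v_p\in I\}\le\big(2|I|/M(x)\big)^\sigma\,\#P_2(x).\tag{6}$$

Pigeonholing again, we find $X_2\subset X_1$ with $|X_2|\gtrapprox1$ on which $M(x)$ has a constant value $M$. By (3), $\#P_2(x)\lesssim wM$, so
$$M\gtrapprox Q.\tag{7}$$
Put $\delta=w/(10M)$. If $\sigma$ is small, then $Q^{-7}\le\delta\le Q^{-1/2}$.

*Step 3: a common square.* Let $x\in X_2$. For $p,p'\in P_2(x)$ we have $|v_p-v_{p'}|\le M$ and $|b_p-b_{p'}|\le M+2w\le2M$. Hence there is $z(x)=(V,B)\in M\mathbb Z^2$ with
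$$|v_p-V|\le3M,\qquad|b_p-B|\le3M\qquad(p\in P_2(x)).$$
For $x'$ in the union in (5), it follows that $|\gamma(x')-Vx'-B|\le7M$.

Apply Lemma 3(2) to the function $\gamma/M$, with integer slopes and width $7$. It shows that $z(x)$ takes $\lessapprox1$ values. So $z(x)$ has a constant value $z$ on a set $X_3\subset X_2$ with $|X_3|\gtrapprox1$. Put
$$P_*=\bigcup_{x\in X_3}P_2(x).$$
The slopes of $P_*$ lie in an interval of length $6M$.

*Step 4: the incidence estimate.* Let $\Sigma$ be a maximal $4\delta$-separated subset of $X_3$. Then $\#\Sigma\gtrapprox M$. The lines
$$\ell_x=\{(v,b):vx+b=\gamma(x)\},\qquad x\in\Sigma,$$
have $\delta$-separated directions.

For $p\in P_2(x)$, the point $(v_p,b_p)$ is within $w$ of $\ell_x$. Take the disc of radius $w$ centred at its orthogonal projection onto $\ell_x$, and let $Y_x$ be the union of these discs over $p\in P_2(x)$. By (3) they have overlap $O(w^2)$. Therefore
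$$|Y_x|\gtrsim\#P_2(x)\gtrapprox Q,\qquad\Big|\bigcup_{x\in\Sigma}Y_x\Big|\lesssim w^2\,\#P_*.\tag{8}$$

Translate by $-z$ and dilate by $1/(10M)$. Each $Y_x$ becomes a union of $\delta$-discs in the unit disc, centred on the image of $\ell_x$. The size hypothesis of Theorem B holds with some $\lambda\gtrapprox Q/M$.

We check the two-ends hypothesis. The discs meeting a given $\delta\times\delta^\sigma$ tube come from indices $p$ whose slopes lie in an interval of length $O(M\delta^\sigma)$. By (6) and (8), the proportion of the rescaled $Y_x$ in that tube is at most
$$Cw^2\delta^{\sigma^2}\le C\delta^{\sigma^2-4\varepsilon}\le\delta^{\sigma^2/2}$$
for large $Q$.

Apply Theorem B with $\varepsilon_1=\sigma$, $\varepsilon_2=\sigma^2/2$ and $\nu=\sigma/2$, and undo the dilation. Since $\delta^\sigma\gtrapprox1$, (8) gives
$$\#P_*\gtrapprox(Q/M)^{1/2}\cdot M\cdot Q=Q^{3/2}M^{1/2}.$$
Since $\#P_*\le Q^{2+\varepsilon}$, this forces $M\lessapprox Q$. By (7), it also gives $\#P_*\gtrapprox Q^2$. A sufficiently small choice of $\sigma$ proves the lemma. ∎

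## 4. Proof of Theorem 2

Constants in this section depend only on $A$. Put $\theta=\varepsilon/2$, with $\varepsilon$ from Lemma 4. The kernel of $UU^*$ is
$$K(x,x')=\int e^{i((\gamma(x)-\gamma(x'))\eta-(x-x')\Phi(\eta))}|\psi(\eta)|^2\,d\eta.$$

**Proposition 5.** *If $X,X'\subset F$ and $\operatorname{dist}(X,X')\ge1/4$, then $\|1_XK1_{X'}\|\lesssim D(F)^\theta$.*

*Proof.* We may assume $|F|>0$.

*Step 1: wave packets.* Fix a real $\chi\in C_c^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\chi(\eta-n)^2=1$. For each integer $n$ with $\operatorname{dist}(n,\Omega)<1$, let $\eta_n$ be the point of $\Omega$ nearest to $n$, and put $v_n=\Phi'(\eta_n)$. Since $|\Phi''|\sim1$, (3) holds. For $p=(n,b)\in\mathbb P$ define
$$W_p(x,y)=\frac1{\sqrt{2\pi}}\int e^{i((y-b)\eta-x\Phi(\eta))}\psi(\eta)\chi(\eta-n)\,d\eta,\qquad u_p(x)=W_p(x,\gamma(x)).$$

On the support of the integrand, the first three derivatives of $\Phi(\eta)-v_n\eta$ are $O(1)$. Three integrations by parts give
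$$|W_p(x,y)|\lesssim(1+|x|)^3(1+|y-v_nx-b|)^{-3}\qquad(x,y\in\mathbb R).\tag{9}$$
In particular, $|u_p|\lesssim(1+\Delta_p)^{-3}$ on $[0,1]$.

For $P\subset\mathbb P$ put
$$K_P(x,x')=\sum_{p\in P}u_p(x)\overline{u_p(x')}.$$
Parseval's identity for Fourier series on $[n-\pi,n+\pi]$, summed over $n$, gives $K=K_{\mathbb P}$.

Let $(x,x')\in X\times X'$. By Lemma 3(1), there are $O(4^j)$ indices $p$ with $\max(\Delta_p(x),\Delta_p(x'))\le2^j$. Hence, for $w\ge1$,
$$\sum_p|u_p(x)u_p(x')|\lesssim1,\qquad\sum_{p:\ \max(\Delta_p(x),\Delta_p(x'))>w}|u_p(x)u_p(x')|\lesssim w^{-1}.\tag{10}$$

*Step 2: sorting by density.* Put
$$d_p=\int_F(1+\Delta_p(x))^{-3}\,dx\in(0,1].$$
Splitting $F$ according to the integer part of $\gamma(x)-v_px-b_p$ shows that $d_p\lesssim D(F)$. For $Q=1,2,4,\dots$ let
$$\mathbb P_Q=\{p:(2Q)^{-1}<d_p\le Q^{-1}\}.$$
This set is empty unless $Q\gtrsim1/D(F)$. By (10), the series $\sum_QK_{\mathbb P_Q}$ converges to $K$ in $L^2(X\times X')$. So it suffices to prove
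$$\|1_XK_{\mathbb P_Q}1_{X'}\|\lesssim Q^{-\varepsilon/2}.\tag{11}$$
For bounded $Q$ this follows from (10). Assume that $Q$ is large, and use the notation of Lemma 4.

We have
$$d_p\lesssim\sum_{j\ge0}8^{-j}|\{x\in F:\Delta_p(x)\le2^j\}|.$$
So for each $p\in\mathbb P_Q$ there is $j\ge0$ with $|\{\Delta_p\le2^j\}|\gtrsim4^j/Q$. By Lemma 3(2),
$$\#\mathbb P_Q\lesssim\sum_{j\ge0}4^j\,16^{-j}Q^2\log Q\lesssim Q^2\log Q.$$
Also $|F_p|\le(1+w)^3/Q$ for $p\in\mathbb P_Q$. Thus every subset of $\mathbb P_Q$ satisfies (4).

Apply Lemma 4 repeatedly, each time removing the set $P_*$ it produces. This partitions $\mathbb P_Q$ into

* a remainder $P'$ with $|G(P')|<Q^{-\varepsilon}$, and
* at most $Q^{1/20+\varepsilon}$ *clusters*, each with slopes in an interval of length $Q^{21/20}$.

*Step 3: the remainder.* By (10), $|K_{P'}|\lesssim1_{G(P')}+Q^{-\varepsilon}$ on $X\times X'$. So $1_XK_{P'}1_{X'}$ has Hilbert–Schmidt norm $O(Q^{-\varepsilon/2})$.

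*Step 4: a cluster.* Let $P_*$ be a cluster, and define
$$Rc=1_F\sum_{p\in P_*}c_pu_p.$$
Then $1_FK_{P_*}1_F=RR^*$. Since $d_p\le1/Q$,
$$\|R\|_{\ell^1\to L^1}\lesssim Q^{-1}.\tag{12}$$

The frequencies $\eta$ of the packets in $P_*$ lie in an interval $\omega\subset\Omega$ of length $M$, where $1\le M\lesssim Q^{21/20}$. On this interval $|\Phi'''|\le A/M$. Fix a Schwartz function $\zeta$ with $|\zeta|\ge1$ on $[0,1]$ and $\operatorname{supp}\widehat\zeta\subset[-1,1]$. Put
$$H_n(x,y)=\zeta(x)\sum_{b:\,(n,b)\in P_*}c_{n,b}W_{n,b}(x,y),\qquad H=\sum_nH_n.$$
The $H_n$ satisfy the support condition of Theorem A, and only $O(M)$ of them are nonzero. By (9), $\|H_n\|_6^6\lesssim\sum_b|c_{n,b}|^6$.

Apply Bernstein's inequality in $y$, then Theorem A with $\nu=1/18$, then Hölder's inequality in $n$:
$$\|Rc\|_6\le\|H\|_{L^6_xL^\infty_y}\lesssim M^{1/6}\|H\|_{L^6(\mathbb R^2)}\lesssim M^{\frac16+\frac1{18}+\frac13}\|c\|_{\ell^6}=M^{5/9}\|c\|_{\ell^6}.$$
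Since $\frac12=\frac25\cdot1+\frac35\cdot\frac16$, Riesz–Thorin interpolation with (12) gives
$$\|R\|_{\ell^2\to L^2}\lesssim Q^{-2/5}M^{1/3}\lesssim Q^{-1/20}.$$

Each cluster therefore contributes $O(Q^{-1/10})$ to (11). All clusters together contribute $O(Q^{-1/20+\varepsilon})$, which is $O(Q^{-\varepsilon/2})$. This proves (11). ∎

*Proof of Theorem 2.* For $r=1,\frac12,\frac14,\dots$, let $\mathcal W_r$ be the set of pairs $(I,I')$ of dyadic subintervals of $[0,1)$ of length $r/4$ that are not adjacent but have adjacent parents. The products $I\times I'$ partition $[0,1)^2$ minus the diagonal. Each interval has at most three partners.

The products with $r<|\Omega|^{-2}$ lie in $\{|x-x'|\le|\Omega|^{-2}\}$. Since $|K|\lesssim|\Omega|$, Schur's test bounds their total contribution by $O(|\Omega|^{-1})$.

Now let $r\ge|\Omega|^{-2}$ and $(I,I')\in\mathcal W_r$. Let $[x_0,x_0+r)$ be the union of the two parents. Put $x=x_0+rs$ and
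$$\tilde\gamma(s)=r^{-1/2}\gamma(x),\quad\tilde\Omega=r^{1/2}\Omega,\quad\tilde\Phi(\eta)=r\Phi(r^{-1/2}\eta),\quad\tilde\psi(\eta)=\psi(r^{-1/2}\eta).$$
The new triple is $A$-admissible, and its kernel satisfies $K(x,x')=r^{-1/2}\tilde K(s,s')$. The images of $I$ and $I'$ are at distance at least $1/4$.

A condition $|\tilde\gamma(s)-\tilde\Phi'(\tilde\eta)s-\tilde b|\le1$ with $\tilde\eta\in\tilde\Omega$ has the form
$$|\gamma(x)-\Phi'(\eta)x-b|\le r^{1/2}\le1,\qquad\eta\in\Omega.$$
So the image of $F\cap[x_0,x_0+r)$ has density at most $D(F)/r$ for the new data. Proposition 5 gives
$$\|1_{F\cap I}K1_{F\cap I'}\|\lesssim r^{1/2}(D(F)/r)^\theta.$$

Because each interval has boundedly many partners, the same bound holds for the sum over $\mathcal W_r$. Since $\theta<1/2$, we can sum over $r$ and obtain
$$\|1_FU\|^2=\|1_FK1_F\|\lesssim D(F)^\theta+|\Omega|^{-1}.\qquad∎$$

## 5. Proof of Theorem 1

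Constants now depend only on $\phi$. Fix a measurable function $t:\mathbb R\to[-1,1]$, and a real $\beta\in C_c^\infty((1/2,4))$ equal to $1$ on $[1,2]$. Let $k_0\ge1$ be large. For $k\ge k_0$ put
$$N_k=2^{ka/2},\qquad L_k=2^{k(a-1)},$$
$$T_kg(x)=N_k^{-1/2}\int e^{i(x\xi+t(x)\phi(\xi))}\beta(2^{-k}\xi)g(\xi)\,d\xi.$$

Let $\mathcal J_k$ be a partition of $\mathbb R$ into intervals of length $L_k$. A *$k$-strip* in $J\in\mathcal J_k$ is a set
$$\tau=\Big\{x\in J:\Big|t(x)+\frac{x}{\phi'(\xi)}-b\Big|\le N_k^{-1}\Big\},\qquad\xi\in[2^{k-1},2^{k+2}],\quad b\in\mathbb R.$$
For measurable $F\subset\mathbb R$ define
$$D_k(F)=\sup_\tau\frac{|F\cap\tau|}{L_k}\le1,$$
where the supremum is over all $k$-strips. The set function $D_k$ is monotone and subadditive.

### One frequency block

**Lemma 6.** $\|1_FT_k\|^2\lesssim D_k(F)^\theta+N_k^{-1}$.

*Proof.* Write $N=N_k$ and $L=L_k$, so that $2^kL=N^2$.

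Fix $J\in\mathcal J_k$ with left endpoint $x_0$. The map $\xi\mapsto\eta=\phi(\xi)/N$ sends $[2^{k-1},2^{k+2}]$ bijectively onto an interval $\Omega$ with $|\Omega|\sim N$. By (2), its inverse $\xi(\eta)$ satisfies
$$|\xi'|\sim2^kN^{-1},\qquad|\xi''|\sim2^kN^{-2},\qquad|\xi'''|\lesssim2^kN^{-3}.$$
Therefore $\Phi(\eta)=-L\xi(\eta)$ and $\psi(\eta)=\beta(2^{-k}\xi(\eta))$ form, with $\Omega$, an $A$-admissible triple, where $A$ is independent of $k$.

Put $x=x_0+Ls$ and $\gamma(s)=Nt(x)$. Then $T_kg(x)=U\tilde g(s)$, where
$$\tilde g(\eta)=N^{-1/2}e^{ix_0\xi(\eta)}g(\xi(\eta))|\xi'(\eta)|,\qquad\|\tilde g\|_{L^2(\Omega)}^2\lesssim L^{-1}\|g\|_2^2.$$
Since $\Phi'(\eta)=-LN/\phi'(\xi)$, the sets $\{|\gamma(s)-\Phi'(\eta)s-b|\le1\}$ correspond exactly to the $k$-strips in $J$. Theorem 2 gives
$$\|1_{F\cap J}T_k\|^2\lesssim D_k(F)^\theta+N^{-1}.\tag{13}$$

Split $1_FT_kT_k^*1_F$ into blocks indexed by pairs $J,J'\in\mathcal J_k$, and let $C_0$ be a large constant. By (13), each block has norm $\lesssim D_k(F)^\theta+N^{-1}$. The same bound holds for the sum of the blocks with $\operatorname{dist}(J,J')\le C_0L$, because each interval then has $O(1)$ partners.

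On the other blocks, $\Lambda:=2^k|x-x'|\ge C_0N^2$. The kernel of $T_kT_k^*$ is
$$N^{-1}2^k\int e^{i\Theta(\xi)}\beta(\xi)^2\,d\xi,\qquad\Theta(\xi)=2^k(x-x')\xi+(t(x)-t(x'))\phi(2^k\xi).$$
By (2), $|\Theta'|\ge\Lambda/2$ and $|\Theta''|+|\Theta'''|\lesssim\Lambda$. Two integrations by parts bound the kernel by $CN^{-1}2^k\Lambda^{-2}$. By Schur's test, these blocks contribute $O(N^{-3})$ in total. ∎

### Exceptional sets

In each $J\in\mathcal J_k$, choose $k$-strips $\tau_1,\tau_2,\dots$ for as long as possible, subject to
$$\Big|\tau_i\setminus\bigcup_{l<i}\tau_l\Big|>N_k^{-1/2}L_k.$$
At most $N_k^{1/2}$ strips are chosen in each $J$. Let $E_k$ be the union of all the chosen strips, over all $J$. By construction,
$$D_k(\mathbb R\setminus E_k)\le N_k^{-1/2}.\tag{14}$$

The next lemma is where we use $a\ne1$. Different frequency blocks travel at different speeds, so their strips are transversal.

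**Lemma 7.** *There is an integer $k_1\ge1$ such that $D_k(E_j)\lesssim N_j^{-1/2}$ whenever $j\ge k_0$ and $k\ge j+k_1$.*

*Proof.* Let $\tau$ be a $k$-strip and $\tau'$ a $j$-strip, with frequencies $\xi$ and $\xi'$. We have $|\phi'(\xi)|\sim L_k$ and $|\phi'(\xi')|\sim L_j$. Since $a\ne1$, for large $k_1$ this implies
$$\Big|\frac1{\phi'(\xi)}-\frac1{\phi'(\xi')}\Big|\gtrsim\frac1{\min(L_j,L_k)}.$$
Subtracting the expressions that define the two strips eliminates $t(x)$, and gives
$$|\tau\cap\tau'|\lesssim N_j^{-1}\min(L_j,L_k).$$
The strip $\tau$ meets at most $2+L_k/L_j$ intervals of $\mathcal J_j$. Each of them contains at most $N_j^{1/2}$ chosen strips. Hence
$$|\tau\cap E_j|\lesssim(2+L_k/L_j)\,N_j^{-1/2}\min(L_j,L_k)\lesssim N_j^{-1/2}L_k.\qquad∎$$

### Summing the blocks

We claim that, uniformly in $t(\cdot)$,
$$\Big\|\sum_{k\ge k_0}|T_kg_k|\Big\|_2\lesssim\Big(\sum_k\|g_k\|_2^2\Big)^{1/2}.\tag{15}$$
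By the triangle inequality, we may restrict $k$ to the set $\mathcal K$ of integers $k\ge k_0$ in one residue class modulo $k_1$.

By Lemma 6 and (14), $\|1_{\mathbb R\setminus E_k}T_k\|\lesssim N_k^{-\theta/4}$. These norms are summable in $k$. So it remains to estimate $\sum_k1_{E_k}|T_kg_k|$.

For $m\ge0$ put
$$E_{k,m}=\big\{x\in E_k:\#\{j\in\mathcal K:j<k,\ x\in E_j\}=m\big\}.$$
For fixed $k$, these sets partition $E_k$. For fixed $m$, they are pairwise disjoint as $k$ ranges over $\mathcal K$.

Suppose $m\ge1$ and $x\in E_{k,m}$. The $m$ indices $j$ in the definition are distinct positive integers, so the largest is at least $m$. Thus $E_{k,m}$ is empty unless $k>m$, and Lemma 7 gives
$$D_k(E_{k,m})\le\sum_{j\in\mathcal K,\ m\le j<k}D_k(E_j)\lesssim2^{-am/4}.$$
The final bound also holds for $m=0$, since $D_k\le1$. By Lemma 6,
$$\|1_{E_{k,m}}T_k\|\lesssim2^{-a\theta m/8}\qquad(k\in\mathcal K,\ m\ge0).$$
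Using the disjointness for each fixed $m$, we conclude that
$$\Big\|\sum_{k\in\mathcal K}1_{E_k}|T_kg_k|\Big\|_2\le\sum_{m\ge0}\Big(\sum_{k\in\mathcal K}\|1_{E_{k,m}}T_kg_k\|_2^2\Big)^{1/2}\lesssim\sum_{m\ge0}2^{-a\theta m/8}\Big(\sum_k\|g_k\|_2^2\Big)^{1/2}.$$
This proves (15).

### Conclusion

Take $g_k=2^{ka/4}\widehat f\,1_{[2^k,2^{k+1})}$. Then $\sum_k\|g_k\|_2^2\lesssim\|f\|_{H^{a/4}}^2$, and $T_kg_k(x)/(2\pi)$ is the contribution of the positive frequencies to $S_{t(x)}\Pi_kf(x)$. The negative frequencies are treated in the same way, after replacing $x$ by $-x$ and $\phi(\xi)$ by $\phi(-\xi)$.

For the finitely many $k<k_0$, use
$$\sup_{|t|\le1}|S_t\Pi_kf|\le|\Pi_kf|+\int_{-1}^1|\partial_tS_t\Pi_kf|\,dt,$$
together with Plancherel's theorem and the local boundedness of $\phi$. Altogether,
$$\Big\|\sum_{k\ge0}|S_{t(x)}\Pi_kf(x)|\Big\|_{L^2_x}\lesssim\|f\|_{H^{a/4}},$$
uniformly in $t(\cdot)$.

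Choose $t(x)$ to maximize a finite partial sum over a finite set of rational times. Each $S_t\Pi_kf(x)$ is continuous in $(x,t)$, so monotone convergence gives the inequality of Theorem 1.

Finally, apply that inequality to $f-\sum_{k\le n}\Pi_kf$. The functions
$$\sup_{|t|\le1}\sum_{k>n}|S_t\Pi_kf|$$
decrease in $n$ and tend to zero in $L^2$, so they tend to zero almost everywhere. For almost every $x$, the series $\sum_kS_t\Pi_kf(x)$ therefore converges uniformly in $|t|\le1$. Its sum is continuous in $t$, and equals $f(x)$ at $t=0$ for almost every $x$. ∎

## 6. Sharpness

Write $S^*f=\sup_{|t|\le1}|S_tf|$. We use the standard wave packet example. For large $k$ let
$$\widehat{f_k}=1_{[2^k,2^k+\rho_k]},\qquad\rho_k=c\,2^k/N_k,$$
with $c$ small. Taylor's theorem and (2) give $|S_tf_k(-t\phi'(2^k))|\gtrsim\rho_k$ for $|t|\le1$. Hence
$$\|S^*f_k\|_2^2\gtrsim\rho_k^2L_k\sim2^{ka/2}\|f_k\|_2^2.$$
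So no estimate holds with regularity $s<a/4$.

Normalize $n$ of these functions, with distinct $k$, in $H^{a/4}$. Translate them far apart and let $f$ be their sum. As the separations tend to infinity, $\|S^*f\|_2^2$ tends to $\sum_k\|S^*f_k\|_2^2\gtrsim n$. On the other hand, $\|f\|_{B^{a/4}_{2,q}}\sim n^{1/q}$.

Combined with Theorem 1, this shows that for $1\le q\le\infty$, the operator $S^*$ is bounded from $B^s_{2,q}(\mathbb R)$ to $L^2(\mathbb R)$ if and only if either $s>a/4$, or $s=a/4$ and $q\le2$.
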